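\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bt}{\bar t}
\newcommand{\sfr}{\mathsf r}
\newcommand{\sfw}{\mathsf w}

\title{Logarithmic boundary corrections for weakly self-avoiding walks in dimension $d=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical behaviour of the four-dimensional weakly self-avoiding walk in a half-space, for small repulsion. The half-space two-point function carries a factor $(\log|x|)^{1/8}$ for each endpoint on the boundary. In particular,the half-space upper bound of Duminil-Copin and Panis for $d>4$, which was expected to persist at the upper-critical dimension, is false there. We also obtain the asymptotic numbers of half-space walks and of bridges, and convergence to the Brownian meander. The proof follows a finite-memory walk as its memory grows, and uses neither the lace expansion nor a field-theoretic representation.
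\end{abstract}

\section{Introduction}

At its upper-critical dimension, a lattice model is predicted to have mean-field exponents, corrected by universal powers of a logarithm. In the presence of a boundary there are additional \emph{surface} exponents, which should receive their own corrections. In this paper we compute these for the Weakly Self-Avoiding Walk (WSAW) on $\mathbb Z^4$.

For $d>4$, mean-field behaviour was obtained with the lace expansion \cite{BS,HS}. Duminil-Copin and Panis \cite{DCP} found another route, built on half-space quantities (see \cite{DMPS} for later developments). They proved that the critical two-point function is of order $|x|^{2-d}$ in the full-space, and of order $|x|^{1-d}$ from the boundary to the interior of a half-space. They expected both estimates to remain true when $d=4$, with logarithms entering only the near-critical exponential factor.

For $d=4$, the available results come from the rigorous renormalisation group and concern the continuous-time WSAW. They include the $|x|^{-2}$ decay of the critical two-point function \cite{BBSa}, and the logarithmic corrections to the susceptibility \cite{BBSb} and to the correlation lengths of finite order \cite{BSTW}. That analysis is carried out on a torus. We know of no earlier rigorous determination of a surface correction for this model.

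We show that the half-space estimate acquires a logarithm when $d=4$. The mechanism is simple. A walk near the wall cannot form the loops that would cross the wall, so it is penalised less than a walk in the bulk. This effective attraction is summable over scales when $d>4$, and just fails to be so when $d=4$.

\paragraph{Notations.} We write $|x|$ for the Euclidean norm. Set $\HH:=\{x\in\mathbb Z^4:x_1\ge0\}$, $\partial\HH:=\{x_1=0\}$, $\HH_n:=\{x_1\ge-n\}$ and $y(x):=x_1+1$. We write $x\equiv n$ if $x_1+\dots+x_4$ has the parity of $n$. The constants $c,C>0$ are absolute and may change from line to line.

\subsection{Definitions and statements of the results}

Let $\lambda\in(0,1)$. A nearest-neighbour path $\omega$ with $|\omega|$ steps has weight
\[
\rho(\omega):=\prod_{0\le i<j\le|\omega|}(1-\lambda\one_{\omega_i=\omega_j}).
\]
Let $c_n(x)$ be the total weight of the $n$-step paths from $0$ to $x$, and $h_n(x)$ that of the ones contained in $\HH$. Let $c_n$ and $h_n$ be their sums over $x$. Let $b_n$ be the total weight of the $n$-step \emph{bridges}, that is, paths from $0$ whose first coordinate is minimal at time $0$ and maximal at time $n$ (ties allowed). Set $\beta_c:=\lim c_n^{-1/n}$ and
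\[
G_\beta(0,x):=\sum_{n\ge0}\beta^nc_n(x),\qquad G^{\HH}_\beta(0,x):=\sum_{n\ge0}\beta^nh_n(x).
\]

\begin{Thm}[Critical two-point functions]\label{thm:G}
Let $d=4$. There exists $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0)$ there are $A,a>0$ for which, as $|x|\to\infty$,
\begin{align}
G_{\beta_c}(0,x)&\sim \frac{A}{|x|^2},\label{eq:Gfull}\\
G^{\HH}_{\beta_c}(0,x)&=\frac{4A\,(a\log|x|)^{1/8}}{|x|^3}\Big(\frac{x_1}{|x|}+o(1)\Big)&&\text{for }x\in\HH,\label{eq:Ghalf}\\
G^{\HH}_{\beta_c}(0,x)&\sim\frac{4A\,(a\log|x|)^{1/4}}{|x|^4}&&\text{for }x\in\partial\HH.\label{eq:Gwall}
\end{align}
Moreover, $A\to2/\pi^2$ and $a\sim32\lambda/\pi^2$ as $\lambda\to0$.
\end{Thm}

Equation \eqref{eq:Gfull} is the discrete-time counterpart of \cite{BBSa}. The exponents in \eqref{eq:Ghalf} and \eqref{eq:Gwall} agree with those suggested by the non-rigorous $\varepsilon$-expansion for the ordinary surface transition \cite{LR,DD}.

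The bootstrap of \cite{DCP} rests on a uniform bound on $\varphi_\beta(\HH_n)=\beta\sum_{x:x_1=n}G^{\HH}_\beta(0,x)$. No such bound holds in dimension four, however small $\lambda$ is.

\begin{Cor}[Failure of the mean-field half-space bounds]
Let $d=4$ and $\lambda\in(0,\lambda_0)$. Then
\[
\sup_{x\in\HH}x_1^3\,G^{\HH}_{\beta_c}(0,x)=\infty,\qquad\liminf_{n\to\infty}\frac{\varphi_{\beta_c}(\HH_n)}{(\log n)^{1/8}}>0.
\]
\end{Cor}
\begin{proof}
For the first claim, apply \eqref{eq:Ghalf} along the first axis. For the second, sum it over the points with $x_1=n$ and $|x|\le2n$.
\end{proof}

Our second main result concerns walks of fixed length. Half-space walks and bridges have been basic objects of the theory since the work of Hammersley and Welsh \cite{HW}.

\begin{Thm}[Half-space walks and bridges]\label{thm:h}
Let $d=4$ and $\lambda\in(0,\lambda_0)$. There exist $A_h,A_b,A_v>0$ such that
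\[
\beta_c^nh_n\sim A_h\frac{(\log n)^{1/4}}{\sqrt n},\qquad\beta_c^nb_n\sim A_b\frac{(\log n)^{1/4}}{n},\qquad\frac{b_nc_n}{h_n^2}\to\frac\pi2 .
\]
Let $\omega$ be an $n$-step path from $0$ in $\HH$, sampled proportionally to $\rho$. Then the process $(A_vn(\log n)^{1/4})^{-1/2}\omega_{\lfloor ns\rfloor}$, $s\in[0,1]$, converges in law. The coordinates of the limit are a Brownian meander and three standard Brownian motions, all independent.
\end{Thm}

The boundary analysis requires fixed-length information in the bulk, so we derive this first. The following asymptotics are those predicted in \cite{Dup}; see \cite[Section~1.3]{BBSb} for a discussion and \cite{BI} for the hierarchical lattice.

\begin{Thm}[Full-space walks]\label{thm:bulk}
Let $d=4$ and $\lambda\in(0,\lambda_0)$. There exists $A_c>0$ such that
\[
\beta_c^nc_n\sim A_c(\log n)^{1/4},\qquad \frac1{c_n}\sum_x|x|^2c_n(x)\sim4A_v\,n(\log n)^{1/4}.
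\]
\end{Thm}

Like the results of \cite{DCP,BBSb}, ours require $\lambda$ to be small. We do not treat near-critical bounds.

\subsection{The fundamental identity}

We view a path as a sequence of steps. We write $\alpha\gamma$ for a concatenation and $X(\omega)$ for the displacement of $\omega$. For real $t\ge0$, let $T$ be the even integer with $T-2\le t<T$, and set
\[
\vartheta_t:=\tfrac12(t-T+2),\quad\chi_t(k):=\min\{1,\tfrac12(t-k+2)_+\},\quad
\rho_t(\omega):=\prod_{i<j}\big(1-\lambda\chi_t(j-i)\one_{\omega_i=\omega_j}\big).
\]
This defines the walk with \emph{memory} $t$. Loops shorter than $T$ are fully penalised, loops of length $T$ are penalised with strength $\vartheta_t\lambda$, and longer loops are free. Let $\mu_t$ be the growth rate of $\sum_{|\omega|=n}\rho_t(\omega)$. By submultiplicativity, $\mu_t\downarrow1/\beta_c$. Set $w_t(\omega):=\mu_t^{-|\omega|}\rho_t(\omega)$. We often drop $t$ from the notation. One has
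\begin{equation}\label{eq:sub}
w(\alpha\gamma)\le w(\alpha)w(\gamma),\qquad w(\alpha\xi\gamma)w(\xi)=w(\alpha\xi)w(\xi\gamma)\ \text{ if }|\xi|\ge T.
\end{equation}
Define
\[
K_n(\alpha,\gamma;x):=\sum_{|\zeta|=n,\ X(\zeta)=x}w(\alpha\zeta\gamma),\qquad K_n(\alpha,\gamma):=\sum_xK_n(\alpha,\gamma;x),
\]
and write $z(n,x)$ and $z(n)$ when $\alpha$ and $\gamma$ are empty. Let $E_n$ be the expectation for the law $w/z(n)$ on $n$-step paths.

The transfer matrix on sequences of $T$ steps is finite and primitive. By the Perron--Frobenius theorem, the following limits exist and are continuous in $t$:
\[
Z_t:=\lim_nz(n),\quad r(\alpha):=\lim_nK_n(\alpha,\emptyset),\quad r^*(\gamma):=\lim_nK_n(\emptyset,\gamma),\quad\sigma_t^2:=\lim_n\frac{E_n|X|^2}{4n}.
\]
Moreover $K_n(\alpha,\gamma)\to r(\alpha)r^*(\gamma)/Z$, and $\sum_{|\zeta|=k}r(\alpha\zeta)=r(\alpha)$. The steps in the middle of a long walk converge to a stationary law $\mathbb P_t$, which is invariant under lattice symmetries and time reversal.

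\begin{Lem}\label{lem:id}
Let $J_s:=\frac{\lambda/2}{1-\lambda\vartheta_t}\one_{\omega_s=\omega_{s+T}}$. For $t\notin2\mathbb Z$ and every function $f$ of the path,
\begin{equation}\label{eq:id}
\partial_tE_n[f]=-\sum_{s=0}^{n-T}\Cov_n(J_s,f),\qquad\kappa_t:=-\partial_t\log\mu_t=\mathbb E_t[J_0].
\end{equation}
\end{Lem}
\begin{proof}
One has $\partial_t\log\rho_t=-\sum_sJ_s$, which gives the first identity. For the second, integrate $\partial_t\frac1n\log\sum_{|\omega|=n}\rho_t(\omega)=-\frac1n\sum_sE_n[J_s]$ in $t$ and let $n\to\infty$.
\end{proof}

The cost of a contact is measured by an escape probability. For $\vartheta\in[0,1]$, let $\chi^\vartheta(k):=\one_{k<0}+\vartheta\one_{k=0}$. For two-sided paths with $\omega_0=\omega'_0=0$, set
\[
e^\vartheta_t:=\prod_{(i,j)\ne(0,0)}\big(1-\lambda\chi^\vartheta(j-i)\chi_t(|i|+|j|)\one_{\omega_i=\omega'_j}\big),\qquad u_t^\vartheta:=\lambda\,\mathbb E_t\otimes\mathbb E_t[e_t^\vartheta].
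\]
Section~\ref{sec:wall} adds a boundary amplitude $B_t$. We will deduce from \eqref{eq:id} that the logarithmic derivatives of $Z_t,\sigma_t^2,u_t^\vartheta,B_t$ are, to leading order, $t\kappa_t$ times $1,1,-2,\frac12$. We will also show that $t\kappa_t$ is close to $u_t^{\vartheta_t}/(4\pi^2\sigma_t^4t)$. All the exponents follow from these relations.

Several ingredients have precedents. Induction on the memory goes back to \cite{BS}. Escape probabilities are central in Lawler's work on four-dimensional intersections \cite{Law}. The spectral method for local limit theorems is due to Nagaev \cite{Nag}, and Blanc-Renaudie \cite{BR} recently used Markov chain approximations inductively over scales for percolation in $d>6$. The amplitude $B_t$ is a version of the harmonic function used for conditioned walks in \cite{DW,GLL}.

\section{Proof of Theorem~\ref{thm:bulk}}

Throughout, $\lambda$ is sufficiently small. Set $\bt:=t+2$ (and similarly $\bar s,\bar\tau$), and
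\[
D_t:=\big(1+16\pi^{-2}\lambda\log(1+t)\big)^{1/4},\quad g_t:=\lambda D_t^{-4},\quad L:=(\log1/g)^{20},\quad m:=\lceil L\bt\rceil .
\]
Our small parameter is $g=g_t\le\lambda$. Note that $D^2\le g^{-1/2}$ and $\lambda D^{-2}\le g^{1/2}$. Multiplying $\bt$ by a fixed power of $g$ changes $D$ and $g$ by a factor $1+O(g^{1/2})$. The letter $\eta$ denotes any quantity that is $O(g^k)$ for every $k$. Finally,
\[
v_n:=\sigma_t^2n,\qquad p_n(x):=2(2\pi v_n)^{-2}e^{-|x|^2/2v_n}\one_{x\equiv n}.
\]
The proof is a bootstrap on the following condition.

\begin{Def}
We say that $(\mathrm H_t)$ holds if for all $0\le s\le s'\le t$ and $\vartheta\in[0,1]$,
\[
\frac{Z_s}{D_s},\ \frac{4\sigma_s^2}{D_s},\ \frac{u_s^\vartheta D_s^2}{\lambda}\in[\tfrac12,2],\qquad\log\frac{\mu_s}{\mu_{s'}}\le\frac{g_s^{9/10}}{\bar s}.
\]
\end{Def}

Under $(\mathrm H_t)$, for $\tau\le t$,
\begin{equation}\label{eq:comp}
w_t(\omega)\le\exp\big(g_\tau^{9/10}|\omega|/\bar\tau\big)\,w_\tau(\omega).
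\end{equation}
We first derive mixing estimates from $(\mathrm H_t)$. We then use them to compute the weight of a contact, and finally improve $(\mathrm H_t)$.

\subsection{Mixing of the finite-memory walk}

We abbreviate $\sfr:=r(\alpha)r^*(\gamma)/Z$ and $\sfw:=w(\alpha)w(\gamma)$. The next proposition is proved in Appendix~\ref{app}.

\begin{Prop}[Mixing and local limit theorem]\label{prop:mix}
Assume $(\mathrm H_t)$.
\begin{enumerate}
\item[(a)] For all $n,R\ge1$ and all $x$, one has $z(n)\le g^{-1}$ and $z(n,x)\le g^{-C}v_n^{-2}$. The $n$-step paths with $\max_k|\omega_k|>R\sqrt{v_n}$ have total weight at most $g^{-C}e^{-cR}$.
\end{enumerate}
Furthermore, for all paths $\alpha,\gamma$, all $n\ge m$ and all $x\equiv n$:
\begin{enumerate}
\item[(b)] $K_n(\alpha,\gamma)=\sfr+\eta\sfw$.
\item[(c)] $K_n(\alpha,\gamma;x)=\sfr\big[p_n(x)+O((m/n)^{1/2}v_n^{-2})\big]+\eta\sfw v_n^{-2}$.
\item[(d)] $K_n(\alpha,\gamma;x)=P(x)+\eta\sfw v_n^{-2}$, where $P=P_{n,\alpha,\gamma}$ is smooth on $\mathbb R^4$ and $|\nabla^kP|\le C(\sfr+\eta\sfw)v_n^{-2-k/2}$ for $k\le2$.
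\end{enumerate}
\end{Prop}

Summing (b) and (c) over longer and longer prefixes of $\alpha$, or suffixes of $\gamma$, gives the same estimates for sums of $r^*(\alpha\zeta\gamma)$ or $r(\alpha\zeta\gamma)$. We can therefore iterate them. For a bounded number of \emph{gaps} $\zeta_i$ of lengths $n_i\ge m$,
\begin{equation}\label{eq:gaps}
\sum_{\zeta_1,\dots,\zeta_k}w(\alpha_0\zeta_1\alpha_1\cdots\zeta_k\alpha_k)=\frac{r(\alpha_0)r^*(\alpha_k)}Z\prod_{0<i<k}\mathbb P_t(\alpha_i)+\eta\prod_iw(\alpha_i).
\end{equation}
Prescribing $X(\zeta_i)=x$ multiplies the main term by the bracket in (c), and the error by $v_{n_i}^{-2}$.

\paragraph{Negligible terms.} Until Section~\ref{sec:concl}, all walks have length at most $g^{-5}\bt$. By \eqref{eq:sub}, we may cut a walk into a bounded number of pieces and apply (a) to each. This \emph{crude bound} gives the right order up to a power of $g$; for instance $E_n[J_s]\le g^{-C}\lambda v_T^{-2}$. A term is \emph{negligible} if it is $\eta$ times the crude bound.

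The terms containing $\eta$ above always give negligible contributions. So do the paths that oscillate by more than $L\sqrt{v_k}$ on a given interval of length $k$, even when weighted by a power of the displacement. If a displacement is also prescribed, as it is by $J_s$, we first split the interval into at most four parts. One part has large oscillation, and we use the bound on $z(n,x)$ on a piece disjoint from it. We discard such paths without further comment, and write $\simeq$ for equality up to negligible terms. For example, (a) and (c) give
\begin{equation}\label{eq:var}
E_n|X|^2=4v_n\big(1+O(L^C(\bt/n)^{1/2})\big)\qquad(m\le n\le g^{-5}\bt).
\end{equation}

\begin{Lem}\label{lem:centre}
Let $n\ge10m$ and $F_s:=J_s-E_n[J_s]$. Write $\omega=\alpha\omega^\circ\gamma$, where $\omega^\circ$ is the part in $[s-2m,s+T+2m]\cap[0,n]$. Then
\[
\sum_{\omega^\circ}w(\omega)F_s=\eta\lambda v_T^{-2}\sfw,\qquad\sum_{\omega^\circ}w(\omega)F_sX(\omega^\circ)=\eta\lambda v_T^{-3/2}\sfw.
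\]
\end{Lem}
\begin{proof}
The first claim follows from \eqref{eq:gaps}, since $F_s$ is centred. For the second, write $X(\omega^\circ)=Y+Y'$, where $Y$ comes from the steps within distance $m$ of $[s,s+T]$. By \eqref{eq:gaps}, $F_s$ decouples from $(\alpha,Y',\gamma)$, and $F_sY$ decouples from $(\alpha,\gamma)$. The mean of $F_sY$ vanishes by the symmetry $x\mapsto-x$.
\end{proof}

\subsection{The weight of a contact}

Let $t\ge t_1:=\lambda^{-1/30}$, assume $(\mathrm H_t)$, and let $L^2\le M\le g^{-1/200}$. A \emph{diagram} $W_t$ is one of the following measures, with $t\le n\le M\bt$:
\begin{enumerate}
\item[(I)] one walk indexed by $[0,n]$, with weight $w_t$;
\item[(II)] two walks indexed by $[-n,n]$, where $n\ge2m$, with $\omega_0=\omega_0'=0$ and weight $w_t(\omega)w_t(\omega')e_t^\vartheta$.
\end{enumerate}
A diagram may carry one \emph{mark}. This is either a factor $J_s$ on one of the walks or, in case (II), a factor
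\[
J_{ij}:=\frac{\lambda\chi^\vartheta(j-i)/2}{1-\lambda\vartheta_t\chi^\vartheta(j-i)}\one_{\omega_i=\omega'_j},\qquad|i|+|j|=T,\quad j\le i.
\]
Note that $\partial_te_t^\vartheta=-e_t^\vartheta\sum J_{ij}$. The \emph{contacts} of a diagram are its mark and, in case (II), the pair $(0,0)$. The \emph{separation} $\ell$ of a marked diagram is the least distance between two contact times or endpoints of the same walk. For the mark $J_{ij}$, we also take the minimum with $|i-j|$. The \emph{size} $\Sigma$ is $Z$ in case (I) and $Z^2u_t^\vartheta/\lambda$ in case (II), multiplied if there is a mark by
\[
\hat\kappa:=u_t^{\vartheta_t}(2\pi v_T)^{-2}\asymp g\,\bt^{-2}.
\]

Let $\bar\tau\le\ell/10$. The \emph{$\tau$-window} of a contact $(i,j)$ consists of the other pairs $(i+i',j+j')$, with their strengths multiplied by $\chi_\tau(|i'|+|j'|)$. Given the contact, the product over the window depends only on the steps near $i$ and $j$.
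\begin{itemize}
\item For the contact $(0,0)$, this product is $e_\tau^\vartheta$.
\item For a mark $J_s$ it is a copy of $e_\tau^{\vartheta_t}$, since $\chi_t(T+j'-i')=\chi^{\vartheta_t}(j'-i')$ for even $j'-i'$.
\item For a mark $J_{ij}$ one has $|i+i'|+|j+j'|=T\pm i'\pm j'$. The product is again $e_\tau^{\vartheta_t}$, up to time reversals of the walks.
\end{itemize}
Let $W_\tau$ be the measure obtained by replacing $w_t$ with $w_\tau$, keeping only the $\tau$-windows among the remaining pair factors, and giving the marked pair the weight $\lambda/2$ times its indicator. By \eqref{eq:comp}, $W_t\le2W_\tau$ when $\bar\tau\ge g^{4/5}\bt$.

Each contact prescribes a signed sum of the steps in a set $I$ made of one or two intervals. Proposition~\ref{prop:mix} gives
\begin{equation}\label{eq:release}
K_n(\alpha,\gamma;x)\le Cv_n^{-2}\big(K_n(\alpha,\gamma)+\eta\sfw\big).
\end{equation}
Suppose that $I$ contains a gap of length $n\ge2L\bar\tau$ on which only $w_\tau$ and this constraint depend. Applying \eqref{eq:release} at memory $\tau$, we may then \emph{release} the constraint at the cost of a factor $Cv_n^{-2}$.

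\begin{Lem}[Upper bounds]\label{lem:up}
A marked diagram has mass at most $CD^2\Sigma$. If $\ell\ge g^{3/4}\bt$, it has mass at most $C\Sigma$.
\end{Lem}
\begin{proof}
For the second bound, take $\bar\tau=g^{4/5}\bt$. Release the mark in $W_\tau$ using a gap of length at least $T/10$, and factorise by \eqref{eq:gaps}. Each window contributes $u_\tau/\lambda\asymp u_t/\lambda$. For the first bound, do the same with $\bar\tau=g^{1/100}\bt$, omitting the window of the mark. This needs no separation and loses a factor $\lambda/u_t\le2D^2$. If $g^{4/5}\bt<2$, then $D\le2$ and the first bound implies the second.
\end{proof}

From now on, $\bar\tau:=g^{1/100}\bt$ and $\bar\tau':=g^{1/50}\bt$ unless stated otherwise. We write $\|\cdot\|$ for the total variation norm.

\begin{Lem}[Lowering the memory]\label{lem:low}
If the diagram is unmarked, or if $\ell\ge\bt/M$, then $\|W_t-W_\tau\|\le M^2g^{1/3}\Sigma$.
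\end{Lem}
\begin{proof}
The normalisations $\mu_t^{-n}$ and $\mu_\tau^{-n}$ differ by a factor $1+O(g^{1/2})$. Apart from this, $W_t$ is $W_\tau$ times factors in $[1-\lambda,1]$ attached to at most $CM^2\bt^2$ \emph{extra} pairs. Such a factor equals $1$ unless the pair is in contact. Since $W_\tau\le2W_{\tau'}$, it suffices to bound $\lambda$ times the $W_{\tau'}$-mass of a contact at an extra pair.

Let $I'$ be the set of steps of the extra pair, and $I$ that of the mark. Then $|I'|>\tau$. Also $|I\triangle I'|>\tau$. If the two pairs involve the same walks, this is because the extra pair is not fully included in the window of the mark. Otherwise it follows from $\ell\ge\bt/M$.

Hence one of $I\setminus I'$ and $I'\setminus I$ contains a gap of length $c\bar\tau$ that avoids the $\tau'$-windows. Only one of the two constraints involves this gap, and we release it. We then release the other one, using any gap of length $c\bar\tau$ in its set of steps that avoids the windows. If there is no mark, a single release suffices. What remains factorises by \eqref{eq:gaps}. The sum over extra pairs is at most
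\[
CM^2\bt^2\cdot\lambda v_{\bar\tau}^{-2}\cdot(\bt/\bar\tau)^2\,\Sigma\le CM^2g^{1/2-1/25}\,\Sigma.\qedhere
\]
\end{proof}

\begin{Prop}[Weight of a contact]\label{prop:eval}
The ratios $Z_\tau/Z_t$, $\sigma_\tau/\sigma_t$ and $u_\tau^\vartheta/u_t^\vartheta$ are $1+O(g^c)$. A marked diagram with $\ell\ge\bt/M$ has mass $(1+O(M^Cg^c))\Sigma$. In case (I), if $s\in[3m,n-T-3m]$, then with $\omega^\circ$ as in Lemma~\ref{lem:centre},
\begin{equation}\label{eq:cov}
\Cov_n\big(J_s,|X(\omega^\circ)|^2\big)=-4v_T\hat\kappa\,\big(1+O(M^Cg^c)\big).
\end{equation}
\end{Prop}
\begin{proof}
For the first claim, apply Lemma~\ref{lem:low} to unmarked diagrams with $n=\lfloor g^{-1/200}\bt\rfloor$. Then use \eqref{eq:gaps} and \eqref{eq:var} at both memories.

For the other claims, we may replace $W_t$ by $W_\tau$. Apply \eqref{eq:gaps} at memory $\tau$, where the $\alpha_i$ are the pieces carrying the windows. The gaps have length at least $\bt/2M$, so the relative error in (c) is $O(M^Cg^c)$. By (a), this holds in $\ell^1$ as well as in $\ell^\infty$. We use the $\ell^\infty$ version for the longest gap in $I$, and the $\ell^1$ version for the others. The pieces $\alpha_i$ have lengths $O(\bar\tau)$ and displacements $O(L\sqrt{v_{\bar\tau}})$. Ignoring these in the Gaussian kernels costs another $O(M^Cg^c)$, as does replacing sums by integrals.

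The windows thus decouple from the gaps. The mark contributes $\frac12u_\tau^{\vartheta_t}p_T(0)$, which is $\hat\kappa(1+O(g^c))$, and the window at $(0,0)$ contributes $u_\tau^\vartheta/\lambda$. For \eqref{eq:cov}, cut the gaps also at the two ends of $\omega^\circ$. The mean of $|X(\omega^\circ)|^2$ is then $4v_{4m}$ with the mark and $4v_{4m+T}$ without it, up to $O(M^Cg^cv_T)$.
\end{proof}

We now fix $M:=g^{-\delta}$. The absolute constant $\delta>0$ is chosen so small that each error $M^Cg^c$ in this paper is at most $1/M$.

\subsection{Wrapping up the proof of Theorem~\ref{thm:bulk}}

\begin{Prop}[Flow in the bulk]\label{prop:flow}
Let $t_1\le t\le t'\le2t$ and assume $(\mathrm H_{t'})$. Then $\kappa_t=\hat\kappa(1+O(g^c))$, and each of
\[
\log\frac{Z_{t'}}{Z_t},\qquad\log\frac{\sigma_{t'}^2}{\sigma_t^2},\qquad-\frac12\log\frac{u^\vartheta_{t'}}{u^\vartheta_t}
\]
equals $\int_t^{t'}s\kappa_s\,ds+O(g^{1+c})$.
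\end{Prop}
\begin{proof}
The formula for $\kappa$ follows from \eqref{eq:id}, \eqref{eq:gaps} and Proposition~\ref{prop:eval}. Take $n=20m$ and keep it fixed as the memory ranges over $[t,t']$. The derivatives below are taken at any memory in this range.

At most $C(k+1)$ marks have separation less than $k$. By Lemma~\ref{lem:up} and Proposition~\ref{prop:eval},
\begin{equation}\label{eq:sumerr}
\sum_{\text{marks}}|\text{mass}-\Sigma|\le C\bt\,\Sigma\,\big(L/M+D^2(g^{3/4}+1/\bt)\big)\le Cg^c\,\bt\,\Sigma.
\end{equation}
Since $z(n)\simeq Z$, the claim for $Z$ follows from
\[
\partial_t\log z(n)=(T-1)\kappa-\sum_{s=0}^{n-T}(E_n[J_s]-\kappa)=T\kappa\,(1+O(g^c)).
\]
Next, $u^\vartheta/\lambda\simeq E[e^\vartheta]$, where $E$ refers to two independent walks indexed by $[-n,n]$. One has
\[
\partial_tE[e^\vartheta]=-\sum_{i,j}E[e^\vartheta J_{ij}]-2\sum_s\Cov(e^\vartheta,J_s).
\]
The first sum has $2T+O(1)$ terms. By \eqref{eq:sumerr}, it equals $2T\kappa E[e^\vartheta](1+O(g^c))$, and the second sum is $O(g^cT\kappa)E[e^\vartheta]$.

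Finally, take $N=\lfloor g^{-4}\bt\rfloor$. By \eqref{eq:var}, $E_N|X|^2=4N\sigma^2(1+O(g^{3/2}))$. Expand $|X|^2$ according to $\omega=\alpha\omega^\circ\gamma$. Lemma~\ref{lem:centre} gives $\Cov_N(J_s,|X|^2)\simeq\Cov_N(J_s,|X(\omega^\circ)|^2)$, and by \eqref{eq:gaps} the latter can be computed in a walk of length $20m$. It is given by \eqref{eq:cov}, except for $O(m)$ values of $s$, for which it is $O(g^{-1}\kappa v_T)$ by Lemma~\ref{lem:up}. Hence $\partial_t\log E_N|X|^2=T\kappa(1+O(g^c))$.
\end{proof}

\begin{Prop}\label{prop:asym}
$(\mathrm H_t)$ holds for every $t$. As $t\to\infty$, the ratios $Z_t/D_t$ and $4\sigma_t^2/D_t$ converge to limits that are $1+O(\lambda^c)$.
\end{Prop}
\begin{proof}
$(\mathrm H_0)$ holds. By continuity, it suffices to show that $(\mathrm H_t)$ implies the same bounds with $1+O(\lambda^c)$ in place of $[\frac12,2]$, and with an extra factor $\frac12$ in the last one.

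For $s\le t_1$, one has $\log(\mu_0/\mu_s)\le C\lambda t_1$ and $u_s^\vartheta=\lambda(1+O(\lambda t_1^2))$. Also $w_s=8^{-n}(1+O(\lambda^{1/2}))$ on paths of length $n=\lfloor\lambda^{-1/4}\rfloor$. By Proposition~\ref{prop:mix}(b) and \eqref{eq:var}, $Z_s$ and $4\sigma_s^2$ are $1+O(\lambda^c)$.

For $s\ge t_1$, sum Proposition~\ref{prop:flow} over dyadic scales, noting that $\sum_kg_{2^k}^{1+c}\le C\lambda^c$. This shows that $Z_s/4\sigma_s^2$ and $16u_s^\vartheta\sigma_s^4/\lambda$ are $1+O(\lambda^c)$. It also gives, for $s\le s'\le2s$,
\begin{equation}\label{eq:s8}
\sigma_{s'}^8-\sigma_s^8=\int_s^{s'}\frac{u_q^{\vartheta_q}\sigma_q^4}{\pi^2q}\,dq+O(\lambda g_s^c).
\end{equation}
Hence $4\sigma_s^2=D_s(1+O(\lambda^c))$. The bound on $\mu$ is improved because $\kappa_q\le Cg_q/q^2$ for $q\ge t_1$, and $\lambda t_1^2=\lambda^{14/15}$. So $(\mathrm H_t)$ holds for all $t$.

Since the errors are summable, $Z_t/\sigma_t^2$ converges, and $u_t^\vartheta\sigma_t^4$ converges uniformly in $\vartheta$ to some $U(\vartheta)$. Then \eqref{eq:s8} gives $\sigma_t^8\sim\pi^{-2}(\int_0^1U)\log t$.
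\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Take $t=n$. On $n$-step paths, $\beta_c^n\rho=(1+O(g^{9/10}))w_t$. Apply Lemma~\ref{lem:low}, and then Proposition~\ref{prop:mix}(b) and \eqref{eq:var} at memory $\tau$. The two quantities in the theorem are thus asymptotic to $Z_n$ and $4\sigma_n^2n$. Proposition~\ref{prop:asym} concludes the proof, with $A_v:=\lim\sigma_n^2/(\log n)^{1/4}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:G} and~\ref{thm:h}}\label{sec:wall}

Let $\cS_k$ be the event that $\omega_0,\dots,\omega_k\in\HH$, and let $y_k:=y(\omega_k)$. Set $\Delta:=L\sqrt{v_{20m}}$, so that oscillations larger than $\Delta$ during $20m$ steps are negligible. Let $N$ be an even integer within a factor $4$ of $g^{-4}\bt$. Define
\[
B_t:=E_N[\one_{\cS_{N/2}}y_N],\qquad B(k):=E_N[\one_{\cS_k}y_k],\qquad\nu(k):=E_N[\one_{\cS_k}].
\]
For the simple random walk, $B(k)=1$. We will show that $B_t$ grows like $\sigma_t$. Let $h^t(k)$ be the $w_t$-weight of the $k$-step paths from $0$ in $\HH$.

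\begin{Def}
We say that $(\mathrm H'_t)$ holds if for every $s\le t$, one has $\sigma_s\le B_s\le4\sigma_s$, and $h^s(k)\le g_s^{-1}k^{-1/2}$ for $g_s^{-1/4}\bar s\le k\le g_s^{-1}\bar s$.
\end{Def}

We prove $(\mathrm H'_t)$ by induction over dyadic scales. In Sections~\ref{sec:llt} and~\ref{sec:flowB} we assume either that $t\le t_1$, or that $(\mathrm H'_{t/2})$ holds.

\subsection{Local limit theorems in the half-space}\label{sec:llt}

Define the \emph{comparison memory} $s(k)$ as the solution of $k=g_s^{-1/2}\bar s$, or as $0$ if $k\le2\lambda^{-1/2}$. By \eqref{eq:comp},
\begin{equation}\label{eq:sk}
w_t\le3w_{s(k)}\quad\text{on $k$-step paths, whenever }s(k)\le t.
\end{equation}
Hence $h^t(k)\le Cg^{-1}k^{-1/2}$ for $k\le\bt$. By \eqref{eq:sub}, $h^t(k)\le g^{-C}k^{-1/2}$ for all $k\le N$.

If $\max_{k\le n}|\omega_k|>R\sqrt{v_n}$ with $R$ large, then the oscillation on some interval $[2^i,2^{i+1}\wedge n]$ exceeds $cR(n/2^i)^{1/4}\sqrt{v_{2^i}}$. Cutting out this interval and summing over $i$ gives, for $n\le N$ and $R\ge0$,
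\begin{equation}\label{eq:htail}
\sum_{|\omega|=n}w(\omega)\one_{\cS_n}\one_{\max_k|\omega_k|\ge R\sqrt{v_n}}\le g^{-C}n^{-1/2}e^{-cR}.
\end{equation}
From now on, crude bounds include \eqref{eq:htail} for each end of the walk that lies on a wall. Negligible terms then have the correct order too. For instance, those in $B_t$ are $\eta$.

For $x,x'\in\HH$, let $K_n^+(\alpha,\gamma;x',x)$ be the sum of $w(\alpha\zeta\gamma)$ over the $n$-step paths $\zeta$ from $x'$ to $x$ in $\HH$. Let $\bar x$ be the reflection of $x$ in $\{x_1=-1\}$, and set
\[
q_n(x',x):=p_n(x-x')-p_n(\bar x-x')=p_n(x-x')\big(1-e^{-2y(x')y(x)/v_n}\big).
\]

\begin{Lem}[Approximate reflection principle]\label{lem:refl}
For $L^2\bt\le n\le N$,
\[
K_n^+(\alpha,\gamma;x',x)=\sfr\big[q_n(x',x)+O(L^C(\bt/n)^{1/12}v_n^{-2})\big]+\eta\sfw v_n^{-2}.
\]
\end{Lem}
\begin{proof}
Let $n':=n(\bt/n)^{1/6}$, and suppose first that $x_1\ge3L\sqrt{v_{n'}}$. Divide time into blocks of length $m$. Decompose the paths $\zeta$ that leave $\HH$ according to the block of their first exit, and let $\zeta'$ be the part up to the end of that block. Every path to $\bar x$ leaves $\HH$. Therefore $K_n(\alpha,\gamma;x-x')-K_n(\alpha,\gamma;\bar x-x')-K_n^+$ equals
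\[
\sum_{\zeta'}\big[K_{n-|\zeta'|}(\alpha\zeta',\gamma;x-x'')-K_{n-|\zeta'|}(\alpha\zeta',\gamma;\bar x-x'')\big],\qquad x'':=x'+X(\zeta').
\]
The terms with $n-|\zeta'|<n'$ or $|y(x'')|>\Delta$ are negligible. For the others, Proposition~\ref{prop:mix}(c) bounds the bracket by $L^C(\bt/n')^{1/2}v_{n'}^{-2}\,r(\alpha\zeta')r^*(\gamma)/Z$, up to a negligible term. No $\zeta'$ is a prefix of another, so $\sum r(\alpha\zeta')\le r(\alpha)$. Since $(\bt/n')^{1/2}v_{n'}^{-2}=(\bt/n)^{1/12}v_n^{-2}$, the claim follows.

If $x_1<3L\sqrt{v_{n'}}$, then $q_n$ is within the error term. So is $K_n^+$, as one sees by moving the wall back by $\lceil3L\sqrt{v_{n'}}\rceil$ and using the first case.
\end{proof}

\begin{Lem}[Approximate optional stopping]\label{lem:stop}
Let $t\le k\le N/2$. Let $f=1$, or $f=J_s$ with $s+T\le k$. Then
\[
E_N[f\one_{\cS_{N/2}}y_N]\simeq E_N[f\one_{\cS_k}y_k]+O(\Delta)E_N[f\one_{\cS_k}].
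\]
\end{Lem}
\begin{proof}
Write $\one_{\cS_{N/2}}=\one_{\cS_k}-\sum_i\one_{\mathcal E_i}$, where $\mathcal E_i$ is the event that the first exit occurs in a block of length at most $m$ ending at time $k_i$. By Proposition~\ref{prop:mix}(b), the increment $y_N-y_{k_i+m}$ decouples from $f\one_{\mathcal E_i}$, and it has mean zero by symmetry. On $\mathcal E_i$ we may assume $|y_{k_i+m}|\le\Delta$. In the same way, $y_N$ can be replaced by $y_{k+m}=y_k+O(\Delta)$ on $\cS_k$.
\end{proof}

\begin{Lem}[Starting from the wall]\label{lem:wall}
Let $\hat B:=|B_t|+1$. For $L^C\bt\le n\le N/2$, with $\varepsilon:=L^C(\bt/n)^c$,
\begin{align}
\nu(n)&\le L^C\hat Bv_n^{-1/2},\qquad B(n)=B_t+O\big(L^C(\bt/n)^{1/2}\hat B\big),\label{eq:ruin}\\
K_n^+(\emptyset,\gamma;0,x)&=r^*(\gamma)\Big[B_t\frac{2y(x)}{v_n}p_n(x)+O(\varepsilon\hat Bv_n^{-5/2})\Big]+\eta w(\gamma)v_n^{-5/2},\label{eq:wall1}\\
K_n^+(\emptyset,\emptyset;0,x)&=Z\Big[B_t^2\frac2{v_n}p_n(x)+O(\varepsilon\hat B^2v_n^{-3})\Big]\qquad\text{if }x\in\partial\HH.\label{eq:wall2}
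\end{align}
\end{Lem}
\begin{proof}
Let $j:=\lfloor n/2L\rfloor$ and $n/2\le i\le n-j$. By Proposition~\ref{prop:mix}(a,c), the event $\cS_i\cap\{0<y_{i+j}\le L^{-4}\sqrt{v_j}\}$ has probability at most $CL^{-1}\nu(i)+\eta n^{-1/2}$. Markov's inequality gives
\[
\nu(i+j)\le\tfrac14\nu(i)+L^4v_j^{-1/2}B(i+j)+\eta n^{-1/2}.
\]
By Lemma~\ref{lem:stop}, $B(i+j)\le\hat B+C\Delta\nu(i+j)$, and the last term can be absorbed in the left-hand side. Thus $\nu(i+j)\le\frac12\nu(i)+L^C\hat Bv_n^{-1/2}$. Iterating $\lfloor L\rfloor$ times from the crude bound gives the first part of \eqref{eq:ruin}. Lemma~\ref{lem:stop} then gives the second.

For \eqref{eq:wall1}, fix the first $k:=\lfloor n(\bt/n)^{1/24}\rfloor$ steps $\alpha$ and apply Lemma~\ref{lem:refl} to the rest. We may assume that $x':=X(\alpha)$ satisfies $|x'|\le L\sqrt{v_k}$. Then
\[
q_{n-k}(x',x)=y(x')\Big[\frac{2y(x)}{v_n}p_n(x)+O\big(L^C(k/n)^{1/2}v_n^{-5/2}\big)\Big].
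\]
Sum over $\alpha\subset\HH$, using $\sum r(\alpha)y(x')\simeq ZB(k)$, $\sum r(\alpha)\simeq Z\nu(k)$ and \eqref{eq:ruin}. The error from Lemma~\ref{lem:refl} contributes $L^C(\bt/n)^{1/12}(n/k)^{1/2}$ to $\varepsilon$. For \eqref{eq:wall2}, treat the last $k$ steps in the same way, by time reversal. The corresponding contribution is $L^C(\bt/n)^{1/12}n/k\le L^C(\bt/n)^{1/24}$.
\end{proof}

By \eqref{eq:ruin}, the choice of $N$ affects $B_t$ only by $O(g^{3/2}\hat B)$. For $t\le t_1$, compare $B(\lfloor\lambda^{-1/4}\rfloor)$ with its value for the simple random walk, as in Proposition~\ref{prop:asym}. This gives
\begin{equation}\label{eq:base}
B_t=1+O(\lambda^c)\qquad(t\le t_1).
\end{equation}

\begin{Lem}[Lowering the memory near a wall]\label{lem:low2}
Let $t\ge t_1$ and consider a diagram of type \textup{(I)} as in Lemma~\ref{lem:low}. Let $j\in\{0,1,2\}$. Let $\mathcal A$ be an event which forces, at $j$ of the two ends, the $\lfloor\bar\tau/10\rfloor$ adjacent steps to stay on a given side of the hyperplane $\{x_1=\mathrm{const}\}$ through that end. Then
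\[
\|\one_{\mathcal A}(W_t-W_\tau)\|\le M^2g^{1/4}\,\bt^{-j/2}\,\Sigma.
\]
If there is no mark, $n=t$, and $\mathcal A$ also prescribes $X(\omega)=x$ with $|x|\ge g^{1/400}\sqrt{v_n}$, then the bound gains a factor $v_n^{-2}$.
\end{Lem}
\begin{proof}
Repeat the proof of Lemma~\ref{lem:low}. Keep from $\mathcal A$ only the conditions on the $j$ end segments, and choose the gaps outside these segments. By \eqref{eq:ruin} at memory $\tau'$, where $B_{\tau'}\asymp\sigma_{\tau'}$, each segment contributes a factor at most $L^C\bar\tau^{-1/2}$ to the final factorisation.

A prescribed endpoint is handled like a mark with $I=[0,n]$ and no window. The only new case is that of an extra pair with $|I\setminus I'|\le\tau$. A contact at any such pair forces an oscillation of at least $|x|/2$ during the first or last $\tau$ steps, and this event is negligible.
\end{proof}

Apply Lemma~\ref{lem:low2} to $B(\lfloor M\bt/2\rfloor)$, which can be computed in a walk of length $\lfloor M\bt\rfloor$, and use \eqref{eq:ruin} at memories $t$ and $\tau$. We get
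\begin{equation}\label{eq:Btau}
B_t=B_\tau(1+O(g^c))\asymp\sigma_t\qquad(t\ge t_1).
\end{equation}
So $\hat B\asymp B_t$ in all cases, and $\nu(k)\le L^Ck^{-1/2}$ in the range of Lemma~\ref{lem:wall}. Since $h^t(k)\le Z\nu(k-m)+\eta k^{-1/2}$, the bound on $h^t$ required in $(\mathrm H'_t)$ follows. It remains to bound $B_t/\sigma_t$.

\subsection{Improving the bound on $B_t$}\label{sec:flowB}

Let $t\ge t_1$. At fixed $N$, the identity \eqref{eq:id} reads
\[
\partial_tB=-\sum_sC_s,\qquad C_s:=E_N[F_s\one_{\cS_{N/2}}y_N].
\]
We first show that loops far from the starting point hardly contribute.

\begin{Lem}\label{lem:far}
For $L^C\bt\le s\le N-T$, one has $|C_s|\le L^C\kappa B\,(\bt/s)^{1+c}$.
\end{Lem}
\begin{proof}
Set $s':=s+T+2m$. Let $\mathcal A\subset\cS_{\lfloor s/3\rfloor}$ be determined by the first $k\le s-4m$ steps. Lemma~\ref{lem:centre} gives
\begin{equation}\label{eq:far1}
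E_N[F_s\one_{\mathcal A}y_N]\simeq0.
\end{equation}
This proves the lemma if $s\ge N/2+4m$, so assume the opposite. Let $R$ be any function of $\omega_{s'}$ and of the later steps, with $|R|\le\Delta$. We claim that, up to a negligible term,
\begin{equation}\label{eq:far2}
|E_N[F_s\one_{\mathcal A}R]|\le L^C\kappa\Delta\,\frac{\bt}{s-k}\,E_N[\one_{\mathcal A}].
\end{equation}
Write $\omega=\alpha\zeta\xi\omega^\circ\gamma$, with $|\alpha|=k$, $|\xi|=T$ and $\omega^\circ$ as in Lemma~\ref{lem:centre}. Then $n:=|\zeta|\ge m$ is of order $s-k$. Fix $\alpha,\gamma$ and $x:=X(\zeta\xi\omega^\circ)$, which together determine $\one_{\mathcal A}R$. By \eqref{eq:sub} and Proposition~\ref{prop:mix}(d), the sum of $w(\omega)F_s$ over the remaining variables is, up to a negligible term,
\[
\sum_{\xi,\omega^\circ}P_{n,\alpha,\xi}\big(x-X(\xi)-X(\omega^\circ)\big)\frac{w(\xi\omega^\circ\gamma)}{w(\xi)}F_s.
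\]
Expand $P$ in the variable $X(\omega^\circ)$. The terms of order zero and one are negligible by Lemma~\ref{lem:centre}. By \eqref{eq:gaps}, the non-negligible part of the remainder is at most
\[
C\Delta^2v_n^{-3}\sum_\xi\frac{r(\alpha)r^*(\xi)}{Z}\cdot\frac{\kappa\,r(\xi)r^*(\gamma)}{Zw(\xi)}=C\Delta^2v_n^{-3}\kappa\,\sfr,
\]
since $\mathbb P_t(\xi)=r^*(\xi)r(\xi)/(Zw(\xi))$. Summing over $|x|\le CL\sqrt{v_n}$, $\alpha$ and $\gamma$ gives \eqref{eq:far2}.

Now split $(s',N/2]$ into blocks of length at most $m$, ending at times $k_i'$. If the first visit to $\HH^c$ after time $s'$ occurs in block $i$, let $R$ be $y_{k'_i+m}$ truncated to $[-\Delta,\Delta]$. Otherwise let $R:=0$. As in Lemma~\ref{lem:stop},
\[
C_s\simeq E_N\big[F_s\one_{\cS_{s'\wedge N/2}}(y_N-R)\big].
\]
Write $\one_{\cS_{s'\wedge N/2}}=\one_{\cS_{\lfloor s/2\rfloor}}-\sum_i\one_{\mathcal E_i}-\one_{\mathcal E_*}$. Here $\mathcal E_i$ is the event that the first exit occurs in the $i$-th block of $(s/2,s-4m]$, ending at time $k_i$. The event $\mathcal E_*$ is that it occurs in $(s-4m,s'\wedge N/2]$.

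Up to negligible paths, each of these exit events implies $\cS_k\cap\{y_k\le\Delta\}$ at the start $k$ of its block. By \eqref{eq:wall1}, this has probability at most
\[
Q:=L^CB\,\Delta v_s^{-1}(\bt/s)^c.
\]
On $\mathcal E_*$ we may replace $y_N$ by $y_{s'+m}=O(\Delta)$. By \eqref{eq:gaps}, this event contributes at most $C\kappa\Delta Q$. For the other terms we use \eqref{eq:far1} and \eqref{eq:far2}. Altogether,
\[
|C_s|\le L^C\kappa\Delta\Big(\nu(\lfloor s/2\rfloor)\frac{\bt}s+Q\sum_i\frac{\bt}{s-k_i}+Q\Big).
\]
The sum over $i$ is at most $L$, and \eqref{eq:ruin} concludes the proof.
\end{proof}

\begin{Prop}[Flow at the boundary]\label{prop:flowB}
One has $\partial_t\log B=\frac12T\kappa\,(1+O(g^c))$.
\end{Prop}
\begin{proof}
Let $s_0:=M^{1/4}\bt$ and $V_s:=E_N[J_s\one_{\cS_{N/2}}y_N]$. By Lemma~\ref{lem:far} and \eqref{eq:sumerr},
\begin{equation}\label{eq:dB}
\partial_tB=\sum_{s\le s_0}(\kappa B-V_s)+O(g^cT\kappa B).
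\end{equation}

\emph{The case $s<\bt/M$.} Lemma~\ref{lem:stop} gives $|V_s|\le C\Delta E_N[J_s\one_{\cS_{s+T}}]$, up to a negligible term. We compute this expectation in a walk of length $3m$ and argue as in Lemma~\ref{lem:up}.

First use $\bar\tau=g^{1/100}\bt$. Omit the window, keep the wall until time $T/2$, and release the mark with a gap in $[0.6T,0.9T]$. By \eqref{eq:ruin} at memory $\tau$, we get $|V_s|\le L^CD^2\kappa B$. If $s\ge g^{3/4}\bt$, we can instead use $\bar\tau=g^{4/5}\bt$, keep the window, and keep the wall until time $s/2$. This gives $|V_s|\le L^C\kappa B(\bt/s)^{1/2}$. As before, the first bound implies the second if $g^{4/5}\bt<2$. Hence these values of $s$ contribute $O(g^cT\kappa B)$ to \eqref{eq:dB}.

\emph{The case $\bt/M\le s\le s_0$.} Let $k:=\lfloor M\bt/2\rfloor$. We compute $E_N[J_s\one_{\cS_k}y_k^j]$ for $j=0,1$ in a walk of length $k+m$, and lower the memory to $\tau$ by Lemma~\ref{lem:low2}. Apply \eqref{eq:wall1} before the loop, and Lemma~\ref{lem:refl} along the loop and after it. The two pieces carrying the window stay in $\HH$ automatically, unless $y_s\le CL\sqrt{v_{\bar\tau}}$. That region contributes only to the error. As in Proposition~\ref{prop:eval}, and by \eqref{eq:Btau}, the result is
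\[
B\sum_{x,x'\in\HH}\frac{2y(x)}{v_s}p_s(x)\cdot\frac{u_t^{\vartheta_t}}2q_T(x,x)\cdot q_{k-s-T}(x,x')\,y(x')^j+O\big(M^Cg^c\kappa Bv_k^{(j-1)/2}\big).
\]
For $j=0$ this is $O(\kappa Bv_k^{-1/2})$. For $j=1$, replace the sums by integrals. The height is a martingale for Brownian motion absorbed at the wall, so the integral over $x'$ equals $y(x)$. The main term is therefore
\[
\kappa B\int_0^\infty\frac{2y^2}{v_s}\frac{e^{-y^2/2v_s}}{\sqrt{2\pi v_s}}\big(1-e^{-2y^2/v_T}\big)dy=\kappa B\Big(1-\Big(1+\frac{4s}T\Big)^{-3/2}\Big).
\]
By Lemma~\ref{lem:stop}, $V_s$ equals this up to $O(L^CM^{-1/2}\kappa B)$. These errors sum to $O(L^CM^{-1/4}T\kappa B)$. The claim now follows from \eqref{eq:dB} and $\int_0^\infty(1+4s)^{-3/2}ds=\frac12$.
\end{proof}

Integrate Proposition~\ref{prop:flowB} over each dyadic interval at fixed $N$, and compare with Proposition~\ref{prop:flow}. Over such an interval, $\log(B_t/\sigma_t)$ varies by $O(g^{1+c})$, including the effect of changing $N$. These errors are summable. With \eqref{eq:base}, this gives $B_t=2\sigma_t(1+O(\lambda^c))$, which closes the induction. Thus $(\mathrm H'_t)$ holds for all $t$, and
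\begin{equation}\label{eq:Basym}
\lim_{t\to\infty}\frac{B_t}{2\sigma_t}\ \text{ exists and equals }1+O(\lambda^c).
\end{equation}

\subsection{Conclusion}\label{sec:concl}

We now take $t=n$, so that $Z,B,\sigma,g$ depend on $n$. Apply Lemma~\ref{lem:low2}, and then Proposition~\ref{prop:mix}(c) and Lemma~\ref{lem:wall} at memory $\tau$. For $|x|\ge g^{1/400}\sqrt{v_n}$ we obtain
\begin{align}
\beta_c^nc_n(x)&=Z\big[p_n(x)+O(g^cv_n^{-2})\big],\label{eq:f0}\\
\beta_c^nh_n(x)&=ZB\big[2y(x)v_n^{-1}p_n(x)+O(g^cv_n^{-5/2})\big]&&(x\in\HH),\label{eq:f1}\\
\beta_c^nh_n(x)&=ZB^2\big[2v_n^{-1}p_n(x)+O(g^cv_n^{-3})\big]&&(x\in\partial\HH).\label{eq:f2}
\end{align}
By \eqref{eq:comp}, these hold as upper bounds without any restriction on $|x|$.

\begin{proof}[Proof of Theorem~\ref{thm:G}]
Let $j=0,1,2$ refer to \eqref{eq:f0}, \eqref{eq:f1}, \eqref{eq:f2} respectively. Choose $n_x$ with $\sigma_{n_x}^2n_x\sim|x|^2$, and let $\Gamma:=g_{n_x}^{-\delta'}$ for a small $\delta'>0$. We sum over $n$.

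The terms with $n>\Gamma n_x$ are bounded by $CZB^jv_n^{-2-j/2}$, which is regularly varying in $n$. Their sum is $o(B_{n_x}^j|x|^{-2-j})$.

For $n<n_x/\Gamma$, cut the walk into four parts of comparable length. One of them has displacement at least $|x|/4$, and one of the two middle parts remains available for the bound on $z(\cdot,\cdot)$. By Proposition~\ref{prop:mix}(a) and \eqref{eq:htail}, the $n$-th term is at most $g^{-C}n^{-2-j/2}e^{-c|x|/\sqrt{v_n}}$. These terms also sum to $o(B_{n_x}^j|x|^{-2-j})$.

In the remaining range, $Z,B,\sigma$ are constant up to a factor $1+o(1)$. The error terms in \eqref{eq:f0}--\eqref{eq:f2} contribute $o(B_{n_x}^j|x|^{-2-j})$ if $\delta'$ is small. The factor $2$ in $p_n$ compensates for parity, and
\[
\int_0^\infty\frac{e^{-|x|^2/2v}}{(2\pi v)^2}\,dv=\frac1{2\pi^2|x|^2},\qquad\int_0^\infty\frac2v\frac{e^{-|x|^2/2v}}{(2\pi v)^2}\,dv=\frac{2}{\pi^2|x|^4}.
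\]
With $A:=\lim Z_t/(2\pi^2\sigma_t^2)$, the three sums therefore have leading terms
\[
A|x|^{-2},\qquad4AB_{n_x}x_1|x|^{-4},\qquad4AB_{n_x}^2|x|^{-4}.
\]
Finally $\log n_x\sim2\log|x|$. Proposition~\ref{prop:asym} and \eqref{eq:Basym} give $B_{n_x}^8\sim a\log|x|$, together with the stated behaviour of $A$ and $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
By Lemma~\ref{lem:low2} we may work at memory $\tau$. Summing \eqref{eq:wall1} over $x$ gives
\[
\beta_c^nh_n\sim ZB\sqrt{2/(\pi v_n)}.
\]
Cut $[0,n]$ into $\Gamma:=\lfloor g^{-\delta'}\rfloor$ nearly equal pieces. Up to negligible paths, each piece oscillates by at most $\ell_0:=2L\sqrt{v_n/\Gamma}=o(\sqrt{v_n})$. Apply \eqref{eq:wall1} to the first piece, and Lemma~\ref{lem:refl} to the others in turn. The law of the positions at the cutting times is then within $\Gamma^Cg^c$, in total variation, of the discretised law of the limit process at these times. For small $\delta'$, this proves the convergence in law.

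For bridges, let $H$ be the first coordinate of the endpoint. Consider first $H\le3\ell_0$. Keep only the lower wall on the first third of the walk and the upper wall on the last third. By \eqref{eq:ruin} and Proposition~\ref{prop:mix}(a,c), these bridges have weight at most $L^CZB^2\ell_0v_n^{-3/2}=o(ZB^2/v_n)$.

For $3\ell_0<H\le L\sqrt{v_n}$, each piece can only touch the wall closer to its starting point. So we can apply \eqref{eq:wall1} to the two end pieces and Lemma~\ref{lem:refl} to the others. The same reduction holds for Brownian motion. It follows that
\[
\beta_c^nb_n=ZB^2\Big(\int_0^\infty\Phi_{v_n}(H)\,dH+o(1/v_n)\Big).
\]
Here $\Phi_v(H)$ is the limit as $y,y'\downarrow0$ of $(yy')^{-1}$ times the transition density in time $v$, from $y$ to $H-y'$, of Brownian motion killed outside $[0,H]$. By scaling, $\int\Phi_v=C_*/v$. The Green function of the interval gives
\[
\int_0^\infty e^{-k^2v/2}\Phi_v(H)\,dv=\frac{2k}{\sinh kH}.
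\]
Differentiating in $k$ and integrating in $H$ yields $C_*=1$. Thus $\beta_c^nb_n\sim ZB^2/v_n$. Since $\beta_c^nc_n\sim Z$, Proposition~\ref{prop:asym} and \eqref{eq:Basym} conclude the proof.
\end{proof}

\appendix
\section{Appendix: proof of Proposition~\ref{prop:mix}}\label{app}

Let $\hat K_n(\theta):=\sum_xe^{i\theta\cdot x}K_n(\alpha,\gamma;x)$. Let $\|\theta\|$ be the distance from $\theta$ to $\{0,(\pi,\pi,\pi,\pi)\}+2\pi\mathbb Z^4$. Call a memory $s$ \emph{good} if at that memory, for all $n\ge g_s^{-1/20}\bar s$ and all $\alpha,\gamma,\theta,x$,
\begin{gather}
|K_n(\alpha,\gamma)-\sfr|\le g^{100}\sfw,\qquad|\hat K_n(\theta)|\le\big(e^{-c_0v_n\|\theta\|^2}+g^{1/50}\big)\sfr+g^{100}\sfw,\label{eq:good1}\\
z(n,x)\le g^{-1}v_n^{-2},\qquad\sum_{|\omega|=n}w(\omega)e^{|X(\omega)|/\sqrt{v_n}}\le g^{-1000}.\label{eq:good2}
\end{gather}
We fix $c_0\in(0,\frac12]$ so that the simple random walk satisfies these bounds for all $n\ge1$. In this appendix, $\bar\tau:=\max(2,g^{1/10}\bt)$. We assume that all memories $s\le\tau$ are good, and prove both the proposition and the goodness of $t$. The conditions above contain no unspecified constants, so this induction gives uniform bounds.

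\paragraph{Step 1: crude bounds.} For $n\le m$ one has $s(n)\le\tau$, where $s(n)$ is as in \eqref{eq:sk}. That inequality uses only \eqref{eq:comp}. With the goodness of $s(n)$ and $(\mathrm H_t)$, it gives
\[
z(n)\le CD\le g^{-1},\qquad z(n,x)\le g^{-C}v_n^{-2},\qquad\sum_{|\omega|=n}w(\omega)e^{c|X(\omega)|/\sqrt{v_n}}\le g^{-C}.
\]
If $\max_k|\omega_k|>R\sqrt{v_n}$, then some dyadic interval, of length $2^i$ say, has displacement at least $cR(n/2^i)^{1/4}\sqrt{v_{2^i}}$. Cutting it out bounds the weight by $g^{-C}\sum_i(n/2^i)\exp(-cR(n/2^i)^{1/4})$. This proves (a) for $n\le m$. Once all memories up to $t$ are known to be good, the same argument proves (a) for all $n$, using the memory $s(n)\wedge t$.

\paragraph{Step 2: the spectral gap.} Let $\Omega$ be the set of $T$-step paths. On $\Omega$, set $\psi:=w_t/w_\tau$ and
\[
\varrho:=\psi\,\frac{r_\tau+g^{40}w_\tau}{\sqrt{Z_\tau}},\qquad\varrho^*:=\psi\,\frac{r^*_\tau+g^{40}w_\tau}{\sqrt{Z_\tau}},\qquad\mathbf m:=\frac{\varrho\varrho^*}{w_t}.
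\]
Both $\varrho/w_t$ and $\varrho^*/w_t$ lie in $[g^{41},g^{-1}]$. Consider the kernels on $L^2(\Omega,\mathbf m)$ given by
\[
\mathcal K_\theta(\xi,\xi'):=\frac1{\varrho(\xi)\varrho^*(\xi')}\sum_{\zeta\in\Omega}e^{i\theta\cdot X(\zeta\xi')}w_t(\xi\zeta\xi').
\]
By \eqref{eq:sub}, $\hat K_n(\theta)=\int f_\theta\,\mathcal K_\theta^jf'_\theta\,d\mathbf m$, where $j=n/2T+O(1)$ and
\[
f_\theta(\xi):=\sum_{\zeta\in\Omega}e^{i\theta\cdot X(\zeta\xi)}\frac{w(\alpha\zeta\xi)}{\varrho^*(\xi)},\qquad f'_\theta(\xi):=\sum_{|\zeta|=n'}e^{i\theta\cdot X(\zeta)}\frac{w(\xi\zeta\gamma)}{\varrho(\xi)}.
\]
Here $n'\in[T,3T)$ is determined by $n$ modulo $2T$.

Let $C_1:=(\mu_\tau/\mu_t)^T=1+O(g^{4/5})$. Dropping the pair factors of $\rho_t/\rho_\tau$ that do not lie inside $\xi$ or $\xi'$ gives
\begin{equation}\label{eq:dom}
w_t(\xi\zeta\xi')\le C_1\psi(\xi)\psi(\xi')w_\tau(\xi\zeta\xi').
\end{equation}
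With \eqref{eq:good1} at memory $\tau$, this gives $0\le\mathcal K_0\le C_1$. Since $\psi\le C_1$ and $r_\tau r^*_\tau/(Z_\tau w_\tau)=\mathbb P_\tau$ on $\Omega$, we also have $\mathbf m(\Omega)\le1+O(g^{4/5})$.

On the other hand, $\mathcal K_0$ has spectral radius $1$, by the definition of $\mu_t$. Its Hilbert--Schmidt norm is therefore at least $1$. This forces $\mathbf m(\Omega)=1+O(g^{4/5})$ and
\begin{equation}\label{eq:HS}
\iint(C_1-\mathcal K_0)^2\,d\mathbf m\,d\mathbf m\le C_1^2\mathbf m(\Omega)^2-\iint\mathcal K_0^2\,d\mathbf m\,d\mathbf m\le Cg^{4/5}.
\end{equation}
So $\mathcal K_0$ is within $O(g^{2/5})$ of the orthogonal projection on the constants.

\paragraph{Step 3: low frequencies.} Let $l:=(\log1/g)^2$, so that $L=l^{10}$, and let $\Delta_0:=l\sqrt{v_T}$. By Step~1, the paths with $|X(\zeta\xi')|>\Delta_0$ contribute $\eta$ to the Hilbert--Schmidt norm, even with a factor $e^{|X|/\Delta_0}$. Hence, for complex $\theta$ with $|\theta|\le c/\Delta_0$,
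\[
\|\mathcal K_\theta-\mathcal K_0\|\le C|\theta|\Delta_0+\eta,\qquad\|f_\theta\|\le Cg^{-42}w(\alpha),\qquad\|f'_\theta\|\le Cg^{-42}w(\gamma).
\]
Taking the Riesz projection on the circle of radius $\frac12$ around $1$ yields $\mathcal K_\theta^j=e^{j\phi(\theta)}\Pi_\theta+O(2^{-j})$. Here $\Pi_\theta$ has rank one and norm at most $2$, and $\phi$ is analytic and bounded, with $\phi(0)=0$. Thus
\begin{equation}\label{eq:spec}
\hat K_n(\theta)=e^{j\phi(\theta)}a(\theta)+O(2^{-j}g^{-84})\sfw,\qquad a(\theta):=\int f_\theta\,\Pi_\theta f'_\theta\,d\mathbf m.
\end{equation}
At $\theta=0$, letting $j\to\infty$ shows that $a(0)=\sfr$. This proves (b). Lattice symmetry, the definition of $\sigma_t$ and Cauchy's estimates give
\[
\phi(\theta)=-v_T\,\theta\cdot\theta+O(\Delta_0^4|\theta|^4).
\]
Let $\theta_0:=l^{-3}v_T^{-1/2}$. For real $\theta$ with $|\theta|\le\theta_0$, it follows that
\begin{equation}\label{eq:gauss}
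|e^{j\phi(\theta)}-e^{-v_n|\theta|^2/2}|\le Cl^4(T/n)e^{-cv_n|\theta|^2}.
\end{equation}
To estimate $a(\theta)$, use \eqref{eq:spec} with $j=\lceil l\rceil$ and the same $f,f'$. By Step~1, the displacement of the corresponding gap is at most $Cl\Delta_0$, outside a set of weight $\eta\sfw$. Comparing with $\theta=0$ gives
\begin{equation}\label{eq:amp}
a(\theta)=\sfr\big(1+O(l\Delta_0|\theta|)\big)+\eta\sfw.
\end{equation}

\paragraph{Step 4: high frequencies.} Let $\theta$ be real with $\|\theta\|\ge\theta_0$. Write $w_t(\xi\zeta\xi')$ as the right-hand side of \eqref{eq:dom} minus a non-negative remainder. By \eqref{eq:good1} at memory $\tau$,
\[
|\mathcal K_\theta|\le C_1\big(e^{-cl^{-6}}+Cg^{1/50}\big)+(C_1-\mathcal K_0)
\]
pointwise. By \eqref{eq:HS}, $\|\mathcal K_\theta\|\le1-cl^{-6}$. Plancherel's identity and Step~1 give $\int\|f_\theta\|\|f'_\theta\|\,d\theta\le g^{-C}v_T^{-2}\sfw$, the integral being over $[-\pi,\pi]^4$. For $n\ge m$ one has $j\ge cl^{10}$, and so
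\begin{equation}\label{eq:high}
\sup_{\|\theta\|\ge\theta_0}|\hat K_n(\theta)|\le\eta\sfw,\qquad\int_{\|\theta\|\ge\theta_0}|\hat K_n(\theta)|\,d\theta\le\eta\sfw v_n^{-2}.
\end{equation}

\paragraph{Step 5: conclusion.} Invert the Fourier transform. For $x\equiv n$, the neighbourhoods of $0$ and of $(\pi,\pi,\pi,\pi)$ contribute equally. Then \eqref{eq:spec}--\eqref{eq:high} give (c). They also give (d), with
\[
P(x):=2\operatorname{Re}\int_{|\theta|\le\theta_0}e^{-i\theta\cdot x}e^{j\phi(\theta)}a(\theta)\frac{d\theta}{(2\pi)^4}.
\]
For $n\ge g^{-1/20}\bt$ and small $\lambda$, the same estimates imply \eqref{eq:good1} and the first bound in \eqref{eq:good2}. For the second bound, apply \eqref{eq:spec} at the sixteen points $\theta=iv_n^{-1/2}(\pm1,\pm1,\pm1,\pm1)$, where $|j\phi|\le C$. This bounds the exponential moment by $Cg^{-84}$. Hence $t$ is good, and the induction is complete.\qed

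\begin{thebibliography}{BSTW17}

\bibitem[BBS15a]{BBSa} R.~Bauerschmidt, D.~C.~Brydges, and G.~Slade. Critical two-point function of the 4-dimensional weakly self-avoiding walk. \emph{Comm. Math. Phys.}, 338:169--193, 2015.

\bibitem[BBS15b]{BBSb} R.~Bauerschmidt, D.~C.~Brydges, and G.~Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. \emph{Comm. Math. Phys.}, 337:817--877, 2015.

\bibitem[BI03]{BI} D.~C.~Brydges and J.~Z.~Imbrie. End-to-end distance from the Green's function for a hierarchical self-avoiding walk in four dimensions. \emph{Comm. Math. Phys.}, 239:523--547, 2003.

\bibitem[BR26]{BR} A.~Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior. Preprint, arXiv:2609.20764, 2026.

\bibitem[BS85]{BS} D.~Brydges and T.~Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.}, 97:125--148, 1985.

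\bibitem[BSTW17]{BSTW} R.~Bauerschmidt, G.~Slade, A.~Tomberg, and B.~C.~Wallace. Finite-order correlation length for four-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins. \emph{Ann. Henri Poincar\'e}, 18:375--402, 2017.

\bibitem[DCP24]{DCP} H.~Duminil-Copin and R.~Panis. An alternative approach for the mean-field behaviour of weakly self-avoiding walks in dimensions $d>4$. arXiv:2410.03649, 2024.

\bibitem[DD81]{DD} H.~W.~Diehl and S.~Dietrich. Field-theoretical approach to static critical phenomena in semi-infinite systems. \emph{Z. Phys. B}, 42:65--86, 1981.

\bibitem[DMPS26]{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade. A random walk approach to high-dimensional critical phenomena. Preprint, arXiv:2605.21438, 2026.

\bibitem[Dup86]{Dup} B.~Duplantier. Polymer chains in four dimensions. \emph{Nuclear Phys. B}, 275:319--355, 1986.

\bibitem[DW15]{DW} D.~Denisov and V.~Wachtel. Random walks in cones. \emph{Ann. Probab.}, 43:992--1044, 2015.

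\bibitem[GLL18]{GLL} I.~Grama, R.~Lauvergnat, and \'E.~Le~Page. Limit theorems for Markov walks conditioned to stay positive under a spectral gap assumption. \emph{Ann. Probab.}, 46:1807--1877, 2018.

\bibitem[HS92]{HS} T.~Hara and G.~Slade. Self-avoiding walk in five or more dimensions I. The critical behaviour. \emph{Comm. Math. Phys.}, 147:101--136, 1992.

\bibitem[HW62]{HW} J.~M.~Hammersley and D.~J.~A.~Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math. Oxford}, 13:108--110, 1962.

\bibitem[Law91]{Law} G.~F.~Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem[LR75]{LR} T.~C.~Lubensky and M.~H.~Rubin. Critical phenomena in semi-infinite systems. I. $\epsilon$ expansion for positive extrapolation length. \emph{Phys. Rev. B}, 11:4533--4546, 1975.

\bibitem[Nag57]{Nag} S.~V.~Nagaev. Some limit theorems for stationary Markov chains. \emph{Theory Probab. Appl.}, 2:378--406, 1957.

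\end{thebibliography}

\end{document}
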